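\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\title[A non-linear Atiyah theorem]{Quotients of matroids, Euler sums and a non-linear Atiyah theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\DeclareMathOperator{\dens}{dens}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\supp}{supp}

\providecommand{\normal}{\trianglelefteq}
\providecommand{\calX}{\mathcal{X}}
\providecommand{\calL}{\mathcal{L}}
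\providecommand{\calF}{\mathcal{F}}
\providecommand{\bbN}{\mathbb{N}}
\providecommand{\bbZ}{\mathbb{Z}}
\providecommand{\bbC}{\mathbb{C}}

\begin{document}

\begin{abstract}
Over a torsion-free elementary amenable group $G$ all $L^2$-Betti numbers are integers.
We prove that this integrality does not depend on linear algebra. Whenever $G$ acts on a matroid, the average rank along F{\o}lner sets is an integer, so that the set of orbits is again a matroid.
There is a multiplicative version, and one for groups with torsion.
The proof rests on an exact formula for virtually abelian groups, which expresses the limit as a finite alternating sum over orbits of boxes.
We deduce integrality theorems for transcendence degrees, degrees of field extensions, indices of subgroups and entropy. We also obtain a proof of the Kropholler--Linnell--Moody zero divisor theorem which uses no $K$-theory.
\end{abstract}

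\maketitle

\section{Introduction}

An approximation theorem identifies the limit of a sequence of normalized integers.
In L\"uck's theorem \cite{Luck1994} these integers are the Betti numbers of finite covers, and in Kionke's equivariant refinement \cite{Kionke} they are multiplicities of representations.
The limit is a von Neumann dimension, which a priori can be any non-negative real number.
The Atiyah conjecture predicts that the only denominators come from finite subgroups. Its basic case is the following.

\begin{theorem}[Linnell \cite{Linnell}]\label{thm:Linnell}
Let $G$ be an elementary amenable group such that the order of every finite subgroup divides $m$.
The $L^2$-Betti numbers of every free cocompact $G$-CW-complex lie in $\frac1m\bbZ$.
\end{theorem}

For torsion-free $G$ this is equivalent to the absence of zero divisors in $\bbC[G]$, which is due to Kropholler, Linnell and Moody \cite{KLM}.
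The main difficulty is already present for crystallographic groups, since these need not have unique products \cite{Promislow}.
It was overcome by Brown \cite{Brown}, Farkas--Snider \cite{FarkasSnider}, Cliff \cite{Cliff} and Moody \cite{Moody}, who used the homological algebra and the Grothendieck groups of Noetherian rings.
The recent theorem of Bunina, Miasnikov and Muliarchyk \cite{BMM} for hyperbolic groups also relies on $K$-theory, in this case that of the reduced $C^*$-algebra.

\medskip

In this article we show that Theorem \ref{thm:Linnell} is a special case of a statement in which no rings or modules occur.
Let an amenable group $G$ act on a matroid with ground set $X$ and rank function $r$. For a finite set $A\subseteq X$ put
\begin{equation}\label{eq:intro}
  r_G(A)=\lim_{F}\frac{r(FA)}{|F|},
\end{equation}
where $F$ runs through a F{\o}lner net of $G$.
If $X=\bbC[G]^n$ and $r$ is the dimension of the linear span, then $r_G(A)$ is the von Neumann rank of the matrix with rows $A$; see \cite{Elek}.
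But $r$ might also be a transcendence degree, or the rank of a matroid which is not representable over any field.

\begin{theorem}\label{thm:matroid}
Let a torsion-free elementary amenable group $G$ act on a matroid $(X,r)$.
Then $r_G$ takes only integer values. It is the rank function of a matroid on the set of orbits $G\backslash X$.
\end{theorem}

The general result allows torsion, and it also covers quantities which behave multiplicatively.
For a real function $r$ on the finite subsets of $X$ we write
\begin{equation*}
  r(A\mid B)=r(A\cup B)-r(B).
\end{equation*}
We call $r$ a \emph{polymatroid} if $r(\emptyset)=0$ and $0\le r(A\mid B')\le r(A\mid B)$ whenever $B\subseteq B'$; that is, $r$ is monotone and submodular.
A \emph{matroid} is an integer valued polymatroid with $r(\{x\})\le1$ for all $x$.
The limit \eqref{eq:intro} exists for every $G$-invariant polymatroid. For a finite group $E$ it is $r_E(A)=r(EA)/|E|$.

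\begin{definition}\label{def:admissible}
An additive submonoid $M\subseteq[0,\infty)$ is \emph{admissible} if
\begin{enumerate}
\item[(M1)] every bounded subset of $M$ is finite, and
\item[(M2)] if $x\in M-M$ and $kx\in M$ for some integer $k\ge1$, then $x\in M$.
\end{enumerate}
A polymatroid $r$ is \emph{$M$-integral} if $r(A\mid B)\in M$ for all finite sets $A$ and $B$.
\end{definition}

The examples to keep in mind are $\frac1m\bbN_0$ and $\log\bbN=\{\log1,\log2,\dots\}$.
For the latter, (M2) says that a positive rational number with an integral power is an integer.

\begin{theorem}\label{thm:main}
Let $G$ be an elementary amenable group, let $r$ be an invariant polymatroid on a $G$-set and let $M$ be admissible.
If $r_E$ is $M$-integral for every finite subgroup $E\le G$, then $r_G$ is $M$-integral.
\end{theorem}

In particular, if $r$ is integer valued and the order of every finite subgroup divides $m$, then $r_G$ has values in $\frac1m\bbZ$.
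Here are some non-linear consequences.

\begin{corollary}\label{cor:examples}
Let $G$ be torsion-free and elementary amenable, and let $F$ run through a F{\o}lner net.
\begin{enumerate}
\item\label{it:trdeg} Let $G$ act on a field $L$, preserving a subfield $k$, and let $A\subseteq L$ be finite. Then $\trdeg_k k(FA)/|F|$ converges to an integer.
\item\label{it:degree} If in addition $A$ is algebraic over $k$, then $[k(FA):k]^{1/|F|}$ converges to an integer.
\item\label{it:index} Let $G$ act by automorphisms on a group $U$, and let $V\le U$ be a subgroup of finite index, not necessarily normal. Then $[U:\bigcap_{g\in F}g(V)]^{1/|F|}$ converges to an integer.
\item\label{it:entropy} Let $(\xi_g)_{g\in G}$ be a stationary process with values in a finite set, such that every finite dimensional marginal is uniform on its support. Then its entropy is the logarithm of an integer.
\end{enumerate}
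\end{corollary}

The next statement is a non-linear form of the zero divisor conjecture. For a linear form $f$ it says that $k[G]$ is a domain.

\begin{corollary}\label{cor:nonlinear}
Let $G$ be torsion-free and elementary amenable, and let $k$ be a field of any characteristic.
For every non-constant rational function $f\in k(x_g\mid g\in G)$ the translates $(gf)_{g\in G}$ are algebraically independent over $k$.
\end{corollary}

For $G=\bbZ^n$ these results follow from a classical argument with a lexicographic order (Lemma \ref{lem:order}). For commuting operators on a matroid, Fornasiero and Kaplan \cite{FornasieroKaplan} construct Hilbert polynomials.
For a crystallographic group that argument leaves the order of the holonomy group as a denominator, and the point is to remove it.

Two limitations should be stated. The consequences for group rings are known; for them only the proof is new.
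Moreover, the method does not reach all amenable groups, and we do not settle the Atiyah conjecture for these; see Question \ref{qu:amenable}.

\subsection*{Methods}
The main step is Theorem \ref{thm:Euler}. If $Q$ is finitely generated and virtually abelian, and $\rho$ is an invariant integer valued polymatroid on $Q$, then
\begin{equation*}
  \lim_F\frac{\rho(F)}{|F|}=\sum_{\sigma\in Q\backslash\Sigma_R}\sgn(\sigma)\,\frac{\rho(B(\sigma))}{|Q_\sigma|}
\end{equation*}
for all large $R$. The sum is finite, the sets $B(\sigma)$ are boxes with sides of length $R$ or $R-1$, and the stabilizers $Q_\sigma$ are finite.
The right hand side has the shape of an orbifold Euler characteristic. It is defined without any order on $Q$, and this is why only finite subgroups appear in the denominators.
To evaluate it we break the symmetry by choosing an order, and then apply Dickson's lemma.

The boxes come from the Kaloujnine--Krasner embedding of $Q$ into a wreath product.
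Combining a lexicographic order with Dickson's lemma is standard in the theory of Hilbert functions; it is used for sumsets in \cite{NathansonRuzsa} and for matroids in \cite{FornasieroKaplan}.
The passage from virtually abelian to elementary amenable groups follows the transfinite induction of \cite{KLM, Linnell}. The Euler sum takes the place of Moody's induction theorem, and the quotient polymatroid takes the place of the Ore localization.

\subsection*{Organization of the article} There are four further sections.

\noindent\ref{sec:polymatroids}. \emph{Polymatroids and their quotients.}
We define $r_G$ and show that quotients can be formed in stages.

\noindent\ref{sec:Euler}. \emph{Euler sums for virtually abelian groups.}
We construct the boxes and prove the exact formula.

\noindent\ref{sec:induction}. \emph{Induction from finite subgroups.}
We show that integrality passes from finite subgroups to virtually abelian groups, and to directed unions.

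\noindent\ref{sec:main}. \emph{Main results and applications.}
We prove the statements of this introduction and discuss their hypotheses.

\section{Polymatroids and their quotients}\label{sec:polymatroids}

All arguments of polymatroids are finite sets, and groups act from the left.
The facts in this section are familiar for entropy, compare \cite{DFR}. We include the proofs.

\subsection{Polymatroids}
Let $r$ be a polymatroid on $X$. We write $r(x\mid B)$ for $r(\{x\}\mid B)$.
If $A$ is totally ordered and $A_{<x}=\{a\in A\mid a<x\}$, then
\begin{equation}\label{eq:chain}
  r(A)=\sum_{x\in A}r(x\mid A_{<x}).
\end{equation}
Pointwise limits of polymatroids are polymatroids.
An admissible monoid $M$ is closed by (M1), so pointwise limits of $M$-integral polymatroids are $M$-integral.

If $G$ acts on $X$, then for finite sets $F\subseteq G$ and $A,C\subseteq X$ the function $B\mapsto r(FB)$ is a polymatroid on $X$, and $K\mapsto r(KA\mid C)$ is a polymatroid on $G$. Both assertions are immediate from the definition.

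\begin{lemma}[Shearer's inequality]\label{lem:Shearer}
If every element of $A$ lies in at least $m$ of the sets $A_1,\dots,A_s$, then $m\,r(A)\le\sum_i r(A_i)$.
\end{lemma}
\begin{proof}
Order $A$. By \eqref{eq:chain} we have $r(A_i)\ge r(A_i\cap A)\ge\sum_{x\in A_i\cap A}r(x\mid A_{<x})$.
Sum over $i$ and use \eqref{eq:chain} again.
\end{proof}

\subsection{The quotient by an amenable group}
A \emph{F{\o}lner net} of $G$ is a net of non-empty finite sets $F\subseteq G$ such that $|FL|/|F|\to1$ for every non-empty finite $L\subseteq G$.
A group is amenable if and only if it has one.
For fixed $L$, all but $o(|F|)$ elements $g\in F$ then satisfy $gL\subseteq F$, and the sets $FL$ form a F{\o}lner net as well.

\begin{definition}
Let $G$ be amenable and let $r$ be an invariant polymatroid on a $G$-set $X$. The \emph{quotient} of $r$ by $G$ is
\begin{equation*}
  r_G(A)=\inf\Bigl\{\frac{r(KA)}{|K|}\Bigm| \emptyset\ne K\subseteq G\text{ finite}\Bigr\}.
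\end{equation*}
For a left invariant polymatroid $\rho$ on $G$ itself we put $\dens(\rho)=\rho_G(\{1\})$.
\end{definition}

\begin{lemma}\label{lem:limit}
For all non-empty finite sets $F,K\subseteq G$ we have
\begin{equation}\label{eq:cover}
  r(FA)\le |FK^{-1}|\,\frac{r(KA)}{|K|}.
\end{equation}
The formula \eqref{eq:intro} holds for every F{\o}lner net.
The function $r_G$ is a polymatroid, and $r_G(A)$ depends only on the image of $A$ in $G\backslash X$.
\end{lemma}
\begin{proof}
Each element of $F$ lies in $gK$ for exactly $|K|$ elements $g\in FK^{-1}$.
Lemma \ref{lem:Shearer}, applied to the invariant polymatroid $K\mapsto r(KA)$ on $G$, gives \eqref{eq:cover}.
Hence $\limsup_F r(FA)/|F|\le r_G(A)$. Since $r_G(A)$ is an infimum, \eqref{eq:intro} follows.
As a limit of polymatroids, $r_G$ is a polymatroid.

If $A'\subseteq GA$, then $A'\subseteq LA$ for some non-empty finite $L\subseteq G$, and so $r(FA')\le r(FLA)$.
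The sets $FL$ form a F{\o}lner net and $|FL|/|F|\to1$. Thus $r_G(A')\le r_G(A)$, which implies the last assertion.
\end{proof}

We regard $r_G$ as a polymatroid on $X$ or on $G\backslash X$, whichever is convenient.

\begin{proposition}\label{prop:stages}
Let $N\normal G$ and $Q=G/N$. Then $r_N$ is a $Q$-invariant polymatroid on $N\backslash X$, and $(r_N)_Q=r_G$.
\end{proposition}
\begin{proof}
For $g\in G$ and $K\subseteq N$ we have $r(KgA)=r(g^{-1}KgA)$. Therefore $r_N(gA)=r_N(A)$.

A bar denotes the image in $Q$. Let $W\subseteq G$ be a non-empty finite set which maps injectively to $Q$, and let $F$ run through a F{\o}lner net of $N$.
Since $|FW|=|F|\,|\overline W|$, we obtain
\begin{equation*}
  r_N(WA)=\lim_F\frac{r(FWA)}{|F|}\ge|\overline W|\,r_G(A).
\end{equation*}
This shows $(r_N)_Q\ge r_G$.

Conversely, let $K\subseteq G$ be finite and non-empty. Splitting $WK^{-1}$ into its intersections with the cosets of $N$, we see that $|FWK^{-1}|/|F|$ converges to $|\overline W\,\overline K{}^{-1}|$.
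Now \eqref{eq:cover}, with $FW$ in place of $F$, yields
\begin{equation*}
  r_N(WA)\le|\overline W\,\overline K{}^{-1}|\,\frac{r(KA)}{|K|}.
\end{equation*}
Divide by $|\overline W|$ and let $\overline W$ run through a F{\o}lner net of $Q$. We get $(r_N)_Q(A)\le r(KA)/|K|$ for all $K$.
\end{proof}

\subsection{Increments as densities}
To prove that $r_G$ is $M$-integral we have to control its increments. Each of them is the density of a polymatroid on the group.

\begin{lemma}\label{lem:contraction}
Let $A,B\subseteq X$ be finite. For finite $K\subseteq G$ put
\begin{equation*}
  \rho(K)=\lim_L r(KA\mid LB),
\end{equation*}
where $L$ runs through the finite subsets of $G$, directed by inclusion.
Then $\rho$ is an invariant polymatroid on $G$, and $\dens(\rho)=r_G(A\mid B)$.
\end{lemma}
\begin{proof}
The net is non-increasing, so the limit exists and is an infimum. It is a limit of polymatroids, and it is invariant because $r(gKA\mid gLB)=r(KA\mid LB)$.

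Let $F$ run through a F{\o}lner net. We have $r(FA\mid FB)/|F|\to r_G(A\mid B)$ and $\rho(F)\le r(FA\mid FB)$. Hence $\dens(\rho)\le r_G(A\mid B)$.

Now fix non-empty finite sets $K,L\subseteq G$. Lemma \ref{lem:Shearer}, applied to $K'\mapsto r(K'A\mid FB)$, gives
\begin{equation*}
  |K|\,r(FA\mid FB)\le\sum_{g\in FK^{-1}}r(gKA\mid FB).
\end{equation*}
There are $|F|+o(|F|)$ terms, and each is at most $r(KA)$.
For all but $o(|F|)$ of them we have $gL\subseteq F$, and then the term is at most $r(KA\mid LB)$.
In the limit $r_G(A\mid B)\le r(KA\mid LB)/|K|$. Take the infimum over $L$ and $K$.
\end{proof}

\subsection{Invariant orders}
The next lemma is the analogue of the formula for entropy conditioned on the past.

\begin{lemma}\label{lem:order}
Let $\rho$ be an invariant polymatroid on an amenable group $Q$. Let $T\le Q$ have finite index and write $Q=\bigsqcup_{y\in Y}Ty$.
Let $<$ be a total order on $Q$ which is invariant under left multiplication by $T$. For $y\in Y$ put
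\begin{equation*}
  \iota_y=\inf\{\,\rho(y\mid K)\mid K\subseteq Q_{<y}\text{ finite}\,\}.
\end{equation*}
Then $[Q:T]\dens(\rho)=\sum_{y\in Y}\iota_y$.
\end{lemma}
\begin{proof}
Let $F$ run through a F{\o}lner net of $T$. Every finite subset of $Q$ lies in $LY$ for some finite $L\subseteq T$, so the sets $FY$ form a F{\o}lner net of $Q$.
By \eqref{eq:chain} and invariance,
\begin{equation*}
  \rho(FY)=\sum_{y\in Y}\sum_{t\in F}\rho\bigl(y\mid (t^{-1}FY)_{<y}\bigr).
\end{equation*}
The term with index $(y,t)$ lies between $\iota_y$ and $\rho(\{y\})$.
For fixed finite $K\subseteq Q_{<y}$ we have $K\subseteq t^{-1}FY$ for all but $o(|F|)$ elements $t\in F$, and for these the term is at most $\rho(y\mid K)$.
Hence $\rho(FY)/|F|$ converges to $\sum_y\iota_y$.
\end{proof}

\section{Euler sums for virtually abelian groups}\label{sec:Euler}

In this section $Q$ is finitely generated and virtually abelian.
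We fix a normal subgroup $T\cong\bbZ^n$ of finite index, where $n\ge0$, and a decomposition $Q=\bigsqcup_{y\in Y}Ty$.

\subsection{A symmetric system of coordinates}
For $1\le i\le n$ define $p_i\colon Q\to\bbZ$ by letting $p_i(ty)$ be the $i$-th coordinate of $t\in T$.
The group $Q$ acts on functions by $(gp)(q)=p(g^{-1}q)$. Let
\begin{equation*}
  \calF=\{\,gp_i+a\mid g\in Q,\ 1\le i\le n,\ a\in\bbZ\,\},
\end{equation*}
and let $J$ be the quotient of $\calF$ by the addition of constants. This is a $Q$-set.
An element of $T$ changes each $p_i$ by a constant. Since $T$ is normal, it acts trivially on $J$. In particular, $J$ is finite.

Choose a representative $f_j\in\calF$ for each $j\in J$. There are unique integers $a(g,j)$ such that
\begin{equation}\label{eq:cocycle}
  f_{gj}(gq)=f_j(q)+a(g,j)\qquad\text{for all }q\in Q.
\end{equation}
By uniqueness, $a(gh,j)=a(g,hj)+a(h,j)$.

\subsection{Frames and boxes}
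Let $R\ge1$ be an integer. The \emph{length} of an interval $\{b,b+1,\dots,c\}\subseteq\bbZ$ is $c-b$.

\begin{definition}
An \emph{$R$-frame} is a family $\sigma=(I_j)_{j\in J}$ of intervals in $\bbZ$, each of length $R$ or $R-1$.
Its \emph{sign} is $\sgn(\sigma)=(-1)^s$, where $s$ is the number of indices $j$ for which $I_j$ has length $R-1$. Its \emph{box} is
\begin{equation*}
  B(\sigma)=\{\,q\in Q\mid f_j(q)\in I_j\text{ for all }j\in J\,\}.
\end{equation*}
The set of $R$-frames with non-empty box is denoted by $\Sigma_R$.
\end{definition}

Different frames may have the same box; they are counted separately.
The group $Q$ acts on frames: the interval of $g\sigma$ with index $gj$ is $I_j+a(g,j)$.
This action preserves signs, and $B(g\sigma)=gB(\sigma)$ by \eqref{eq:cocycle}.

\begin{lemma}\label{lem:frames}
Every box is finite. The stabilizer $Q_\sigma$ of every $\sigma\in\Sigma_R$ is finite.
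The group $T$ acts freely on $\Sigma_R$ with finitely many orbits, and the $Q$-orbit of $\sigma$ consists of $[Q:T]/|Q_\sigma|$ orbits of $T$.
\end{lemma}
\begin{proof}
The functions $p_1,\dots,p_n$ are bounded on a box, so it is finite.
The group $Q_\sigma$ acts freely on the non-empty finite set $B(\sigma)$, hence it is finite.
As $T$ is torsion-free, $T\cap Q_\sigma=\{1\}$. So $T$ acts freely, and the $Q$-orbit of $\sigma$ consists of $[Q:TQ_\sigma]=[Q:T]/|Q_\sigma|$ orbits of $T$.
Finally, every $T$-orbit contains a frame whose box meets $Y$, and there are only finitely many such frames.
\end{proof}

\subsection{A consequence of Dickson's lemma}
Let $P=(\bbN_0\times\bbN_0)^J$, ordered componentwise. We write its elements as $u=(u_j^-,u_j^+)_{j\in J}$.
Put $e_R(R)=1$, $e_R(R-1)=-1$ and $e_R(\ell)=0$ for all other $\ell$, and define the finitely supported function
\begin{equation*}
  \varepsilon_R(u)=\prod_{j\in J}e_R(u_j^-+u_j^+).
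\end{equation*}

\begin{lemma}\label{lem:Dickson}
Let $h$ be a non-increasing real function on $P$ which takes only finitely many values. For all sufficiently large $R$,
\begin{equation*}
  \sum_{u\in P}\varepsilon_R(u)\,h(u)=\min h.
\end{equation*}
\end{lemma}
\begin{proof}
For $v\in P$ let $1_{\ge v}$ be the characteristic function of the orthant $\{u\mid u\ge v\}$.
The function $h$ is a linear combination of the characteristic functions of its sublevel sets.
Each sublevel set is closed upwards. By Dickson's lemma \cite{Dickson} it has only finitely many minimal elements, so it is a finite union of orthants.
An intersection of finitely many orthants is an orthant. By inclusion and exclusion there are a finite set $V\subseteq P$ and real numbers $c_v$ with
\begin{equation*}
  h=\sum_{v\in V}c_v\,1_{\ge v}.
\end{equation*}
Evaluating at a large $u$ gives $\sum_v c_v=\min h$.

Let $v\in V$, put $w_j=v_j^-+v_j^+$ and assume $R\ge w_j$ for all $j$.
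The number of pairs $(u_j^-,u_j^+)\ge(v_j^-,v_j^+)$ with sum $R$ is $R-w_j+1$, and the number with sum $R-1$ is $R-w_j$. Therefore
\begin{equation*}
  \sum_{u\ge v}\varepsilon_R(u)=\prod_{j\in J}\bigl((R-w_j+1)-(R-w_j)\bigr)=1.
\end{equation*}
For large $R$ this holds for all $v\in V$, and the lemma follows.
\end{proof}

\subsection{The exact formula}
\begin{theorem}\label{thm:Euler}
Let $\rho$ be an invariant polymatroid on $Q$ such that the numbers $\rho(q\mid K)$, for $q\in Q$ and finite $K\subseteq Q$, form a finite set.
For all sufficiently large $R$,
\begin{equation*}
  \dens(\rho)=\sum_{\sigma\in Q\backslash\Sigma_R}\sgn(\sigma)\,\frac{\rho(B(\sigma))}{|Q_\sigma|}.
\end{equation*}
\end{theorem}
\begin{proof}
Denote the right hand side by $\chi_R$. Lemma \ref{lem:frames} gives
\begin{equation*}
  [Q:T]\,\chi_R=\sum_{\sigma\in T\backslash\Sigma_R}\sgn(\sigma)\,\rho(B(\sigma)).
\end{equation*}
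Order $T=\bbZ^n$ lexicographically, order $Y$ arbitrarily, and order the elements $ty\in Q$ lexicographically by the pairs $(t,y)$.
This order is invariant under $T$, though in general not under $Q$. By \eqref{eq:chain},
\begin{equation*}
  [Q:T]\,\chi_R=\sum_{\sigma\in T\backslash\Sigma_R}\ \sum_{q\in B(\sigma)}\sgn(\sigma)\,\rho\bigl(q\mid B(\sigma)_{<q}\bigr).
\end{equation*}
The summand is a $T$-invariant function of the pair $(\sigma,q)$. Since $T$ acts freely on $\Sigma_R$, the double sum visits every $T$-orbit of pairs with $q\in B(\sigma)$ exactly once.
Each of these orbits also contains exactly one pair with $q\in Y$. Hence
\begin{equation}\label{eq:regrouped}
  [Q:T]\,\chi_R=\sum_{y\in Y}\ \sum_{\substack{\sigma\in\Sigma_R\\ y\in B(\sigma)}}\sgn(\sigma)\,\rho\bigl(y\mid B(\sigma)_{<y}\bigr).
\end{equation}

Fix $y\in Y$. For $u\in P$ consider the finite set
\begin{equation*}
  C_y(u)=\{\,q\in Q_{<y}\mid -u_j^-\le f_j(q)-f_j(y)\le u_j^+\text{ for all }j\in J\,\}
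\end{equation*}
and put $h_y(u)=\rho(y\mid C_y(u))$. The function $h_y$ does not depend on $R$.
It is non-increasing because $\rho$ is a polymatroid, and it takes finitely many values by assumption.
Every finite subset of $Q_{<y}$ lies in some $C_y(u)$, so $\min h_y$ is the number $\iota_y$ of Lemma \ref{lem:order}.

The $R$-frames $\sigma$ with $y\in B(\sigma)$ correspond bijectively to the elements $u\in P$ with $\varepsilon_R(u)\ne0$, by letting $I_j$ run from $f_j(y)-u_j^-$ to $f_j(y)+u_j^+$.
Under this correspondence $\sgn(\sigma)=\varepsilon_R(u)$ and $B(\sigma)_{<y}=C_y(u)$.
The inner sum in \eqref{eq:regrouped} is thus $\sum_u\varepsilon_R(u)h_y(u)$. By Lemma \ref{lem:Dickson} it equals $\iota_y$ for large $R$.
As $Y$ is finite, Lemma \ref{lem:order} gives $[Q:T]\chi_R=[Q:T]\dens(\rho)$ for large $R$.
\end{proof}

\begin{example}
For $Q=T=\bbZ$ there are two orbits of frames, and the formula reads $\dens(\rho)=\rho(\{0,\dots,R\})-\rho(\{0,\dots,R-1\})$.
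If $Q$ is finite, then $J$ is empty, there is one frame, and the formula reads $\dens(\rho)=\rho(Q)/|Q|$.
\end{example}

\section{Induction from finite subgroups}\label{sec:induction}

Throughout this section $M$ is an admissible monoid.

\subsection{Virtually abelian groups}
\begin{proposition}\label{prop:virtuallyAbelian}
Theorem \ref{thm:main} holds for every finitely generated virtually abelian group $Q$.
\end{proposition}
\begin{proof}
Let $r$ be an invariant polymatroid on a $Q$-set $X$ such that $r_E$ is $M$-integral for all finite $E\le Q$. Taking $E=\{1\}$ we see that $r$ is $M$-integral.
Let $A,B\subseteq X$ be finite and let $\rho$ be the polymatroid on $Q$ from Lemma \ref{lem:contraction}. We have to show that $\dens(\rho)\in M$.

For finite $K,K'\subseteq Q$ we have
\begin{equation*}
  \rho(K\mid K')=\lim_L r(KA\mid K'A\cup LB)\in M.
\end{equation*}
The numbers $\rho(q\mid K)$ lie in $M$ and are at most $\rho(\{1\})$. By (M1) they form a finite set.
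So the infima in Lemma \ref{lem:order} are attained, and with $T$ as in Section \ref{sec:Euler} we obtain
\begin{equation}\label{eq:multiple}
  [Q:T]\dens(\rho)\in M.
\end{equation}

Let $E\le Q$ be finite and let $K\subseteq Q$ be a finite set with $EK=K$. The finite sets $L$ with $EL=L$ are cofinal.
For these the sets $KA\cup LB$ and $LB$ are $E$-invariant, so that $r(KA\mid LB)=|E|\,r_E(KA\mid LB)$. Consequently,
\begin{equation*}
  \frac{\rho(K)}{|E|}=\lim_L r_E(KA\mid LB)\in M.
\end{equation*}
We apply this with $K=B(\sigma)$ and $E=Q_\sigma$. Theorem \ref{thm:Euler} then shows that $\dens(\rho)\in M-M$.
By \eqref{eq:multiple} and (M2) we conclude that $\dens(\rho)\in M$.
\end{proof}

\subsection{Directed unions}
\begin{lemma}\label{lem:union}
Let $H$ be amenable and let $r$ be an invariant polymatroid on an $H$-set. If $r_{H'}$ is $M$-integral for every finitely generated $H'\le H$, then $r_H$ is $M$-integral.
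\end{lemma}
\begin{proof}
By its definition as an infimum, $r_H$ is the pointwise limit of the non-increasing net $(r_{H'})_{H'}$.
\end{proof}

\subsection{The hierarchy of elementary amenable groups}
Let $\calX_0$ be the class of finite groups. For an ordinal $\alpha>0$ let $\calL_\alpha$ be the class of groups all of whose finitely generated subgroups lie in $\bigcup_{\beta<\alpha}\calX_\beta$.
Let $\calX_\alpha$ be the class of groups $G$ with a normal subgroup $N\in\calL_\alpha$ such that $G/N$ is finitely generated and virtually abelian.
By \cite[Lemma~3.1]{KLM} every elementary amenable group lies in some $\calX_\alpha$. The following closure properties are well known.

\begin{lemma}\label{lem:hierarchy}
The classes $\calL_\alpha$ and $\calX_\alpha$ are closed under taking subgroups. A group with a normal subgroup of finite index in one of these classes belongs to the same class.
\end{lemma}
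\begin{proof}
Closure under subgroups is clear from the definitions. We prove the second assertion by induction on $\alpha$; it is obvious for $\calX_0$.
Let $\alpha>0$ and let $G_0\normal G$ have finite index.

Suppose that $G_0\in\calL_\alpha$ and let $H\le G$ be finitely generated. Then $H\cap G_0$ is finitely generated, so it lies in $\calX_\beta$ for some $\beta<\alpha$. By induction $H\in\calX_\beta$. Thus $G\in\calL_\alpha$.

Suppose that $G_0\in\calX_\alpha$, with $N\normal G_0$ as in the definition. Let $N_0\in\calL_\alpha$ be the intersection of the finitely many $G$-conjugates of $N$.
Then $G_0/N_0$ embeds in a finite product of finitely generated virtually abelian groups. So $G/N_0$ is finitely generated and virtually abelian, and $G\in\calX_\alpha$.
\end{proof}

\section{Main results and applications}\label{sec:main}

\subsection{The integrality theorem}
\begin{proof}[Proof of Theorem \ref{thm:main}]
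We prove the theorem for all groups in $\calX_\alpha$ by induction on $\alpha$. For finite groups there is nothing to show.
Let $\alpha>0$ and $G\in\calX_\alpha$. Choose $N\normal G$ in $\calL_\alpha$ such that $Q=G/N$ is finitely generated and virtually abelian.

Let $E\le Q$ be finite and let $H\le G$ be its preimage. By Lemma \ref{lem:hierarchy} we have $H\in\calL_\alpha$.
The hypothesis on finite subgroups is inherited by all subgroups of $G$. So by induction $r_{H'}$ is $M$-integral for every finitely generated $H'\le H$.
By Lemma \ref{lem:union} the polymatroid $r_H$ is $M$-integral, and by Proposition \ref{prop:stages} it equals $(r_N)_E$.

We may therefore apply Proposition \ref{prop:virtuallyAbelian} to the $Q$-invariant polymatroid $r_N$ on $N\backslash X$.
It shows that $(r_N)_Q=r_G$ is $M$-integral.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:matroid}]
Apply Theorem \ref{thm:main} with $M=\bbN_0$. The only finite subgroup is trivial, so $r_G$ is an integer valued polymatroid on $G\backslash X$. It is a matroid because $r_G(\{x\})\le r(\{x\})\le1$.
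\end{proof}

\begin{remark}\label{rem:dichotomy}
Since $r_G$ is an infimum, we have $r_G(\{x\})=1$ if and only if the family $(gx)_{g\in G}$ is independent.
Theorem \ref{thm:matroid} thus contains a dichotomy: either this family is independent, or $r(Fx)=o(|F|)$ along every F{\o}lner net.
\end{remark}

\begin{remark}
Finite subgroups do produce denominators. If $E\le G$ is finite and $r(A)=|A|$ on $X=G/E$, then every point has $r_G$-rank $1/|E|$.
Condition (M1) cannot be dropped either. All finite subgroups of the lamplighter group $(\bbZ/2\bbZ)\wr\bbZ$ are $2$-groups, but its group ring has an element whose kernel has von Neumann dimension $1/3$; see \cite{GLSZ}.
So the conclusion fails for the monoid of non-negative dyadic rationals.
\end{remark}

\subsection{Fields, subgroups and processes}
\begin{proof}[Proof of Corollary \ref{cor:examples}]
Assertion \eqref{it:trdeg} is Theorem \ref{thm:matroid} for the matroid of algebraic independence over $k$.
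In each of the other cases we exhibit an invariant $\log\bbN$-integral polymatroid. Theorem \ref{thm:main} and \eqref{eq:intro} then give the claim.

For \eqref{it:degree} let $X$ be the set of elements of $L$ which are algebraic over $k$, and put $r(A)=\log[k(A):k]$.
Then $r(A\mid B)$ is the logarithm of the integer $[k(A\cup B):k(B)]$, which does not increase when $B$ grows.

For \eqref{it:index} let $X$ be the set of subgroups of finite index in $U$. Let $U_A$ be the intersection of the members of $A$, with $U_\emptyset=U$, and put $r(A)=\log[U:U_A]$.
Then $r(A\mid B)$ is the logarithm of $[U_B:U_A\cap U_B]$. This is the size of the $U_B$-orbit of the trivial coset in $U/U_A$, and it does not increase when $B$ grows.

For \eqref{it:entropy} let $X=G$ and let $r(A)$ be the Shannon entropy of $(\xi_g)_{g\in A}$. This is an invariant polymatroid whose density is the entropy of the process.
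By assumption $r(A)=\log|S_A|$, where $S_A$ is the support of the marginal.
The restriction map $S_{A\cup B}\to S_B$ carries the uniform measure to the uniform measure. So all its fibres have the same size, and $r(A\mid B)$ is the logarithm of this size.
\end{proof}

\subsection{Zero divisors}
We need the following observation. If $F,S\subseteq G$ are finite and non-empty, then there is $F'\subseteq F$ with $|F'|\ge|F|/|S|^2$ such that the sets $gS$ for $g\in F'$ are pairwise disjoint.
Indeed, a maximal $F'$ with the second property satisfies $F\subseteq F'SS^{-1}$.

\begin{proof}[Proof of Corollary \ref{cor:nonlinear}]
Let $G$ act on $k(x_g\mid g\in G)$ by $hx_g=x_{hg}$ and let $r$ be the transcendence degree over $k$.
Choose a finite set $S\subseteq G$ such that $f$ involves only the variables $x_s$ with $s\in S$.
Non-constant rational functions in pairwise disjoint sets of variables are algebraically independent. Hence $r(Ff)\ge|F|/|S|^2$ for every finite $F$.
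The claim follows from Remark \ref{rem:dichotomy}.
\end{proof}

The same argument recovers the linear theorem, including its version for crossed products.

\begin{corollary}[Kropholler--Linnell--Moody \cite{KLM}]
Let $D$ be a division ring and let $G$ be torsion-free and elementary amenable. Every crossed product $D*G$ is a domain.
\end{corollary}
\begin{proof}
Let $X$ be the set of one-dimensional left $D$-subspaces of $D*G$, and let $r(A)$ be the dimension of the sum of the members of $A$.
Left multiplication by the homogeneous units defines an action of $G$ on this matroid.
Let $a\in D*G$ be non-zero and put $x=Da$. Non-zero elements with disjoint supports are linearly independent, so $r(Fx)\ge|F|/|\supp a|^2$.
By Remark \ref{rem:dichotomy} the family $(gx)_{g\in G}$ is independent. This says that $ba\ne0$ for all $b\ne0$.
\end{proof}

\subsection{Epilogue: other amenable groups}
Lemmas \ref{lem:contraction} and \ref{lem:order}, the latter with $T=Q$, show that Theorem \ref{thm:main} also holds for left-orderable amenable groups.
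By Proposition \ref{prop:stages} it then holds for every extension with elementary amenable kernel and left-orderable amenable quotient.

\begin{question}\label{qu:amenable}
Does Theorem \ref{thm:matroid} hold for every torsion-free amenable group?
\end{question}

A positive answer would give the Atiyah conjecture for these groups, and the zero divisor conjecture for them over every field.
Some hypothesis on the group is needed for the latter, since there is a torsion-free group with zero divisors in characteristic two \cite{OpenAI}.
Our proof uses in Lemma \ref{lem:Dickson} that the invariant set $J$ of coordinates is finite, and we have no substitute for this in general.

\begin{thebibliography}{99}

\bibitem{Brown}
K.~A. Brown, \emph{On zero divisors in group rings}, Bull. London Math. Soc. \textbf{8} (1976), 251--256.

\bibitem{BMM}
E.~I. Bunina, A.~Miasnikov, and K.~Muliarchyk, \emph{The strong Atiyah conjecture for torsion-free subgroups of hyperbolic groups}, preprint (2026), arXiv:2612.29630.

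\bibitem{Cliff}
G.~H. Cliff, \emph{Zero divisors and idempotents in group rings}, Canad. J. Math. \textbf{32} (1980), 596--602.

\bibitem{Dickson}
L.~E. Dickson, \emph{Finiteness of the odd perfect and primitive abundant numbers with $n$ distinct prime factors}, Amer. J. Math. \textbf{35} (1913), 413--422.

\bibitem{DFR}
T.~Downarowicz, B.~Frej, and P.-P. Romagnoli, \emph{Shearer's inequality and infimum rule for Shannon entropy and topological entropy}, Dynamics and numbers, Contemp. Math., vol. 669, Amer. Math. Soc., 2016, pp.~63--75.

\bibitem{Elek}
G.~Elek, \emph{The strong approximation conjecture holds for amenable groups}, J. Funct. Anal. \textbf{239} (2006), 345--355.

\bibitem{FarkasSnider}
D.~R. Farkas and R.~L. Snider, \emph{$K_0$ and Noetherian group rings}, J. Algebra \textbf{42} (1976), 192--198.

\bibitem{FornasieroKaplan}
A.~Fornasiero and E.~Kaplan, \emph{Hilbert polynomials for finitary matroids}, Pacific J. Math. \textbf{333} (2024).

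\bibitem{GLSZ}
R.~I. Grigorchuk, P.~Linnell, T.~Schick, and A.~\.Zuk, \emph{On a question of Atiyah}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{331} (2000), 663--668.

\bibitem{Kionke}
S.~Kionke, \emph{Characters, $L^2$-Betti numbers and an equivariant approximation theorem}, arXiv:1702.02599.

\bibitem{KLM}
P.~H. Kropholler, P.~A. Linnell, and J.~A. Moody, \emph{Applications of a new $K$-theoretic theorem to soluble group rings}, Proc. Amer. Math. Soc. \textbf{104} (1988), 675--684.

\bibitem{Linnell}
P.~A. Linnell, \emph{Division rings and group von Neumann algebras}, Forum Math. \textbf{5} (1993), 561--576.

\bibitem{Luck1994}
W.~L\"uck, \emph{Approximating $L^2$-invariants by their finite-dimensional analogues}, Geom. Funct. Anal. \textbf{4} (1994), 455--481.

\bibitem{Moody}
J.~A. Moody, \emph{Brauer induction for $G_0$ of certain infinite groups}, J. Algebra \textbf{122} (1989), 1--14.

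\bibitem{NathansonRuzsa}
M.~B. Nathanson and I.~Z. Ruzsa, \emph{Polynomial growth of sumsets in abelian semigroups}, J. Th\'eor. Nombres Bordeaux \textbf{14} (2002), 553--560.

\bibitem{OpenAI}
OpenAI, \emph{A torsion-free group algebra with zero divisors}, preprint (2026), github.com/openai/math.

\bibitem{Promislow}
S.~D. Promislow, \emph{A simple example of a torsion-free, non unique product group}, Bull. London Math. Soc. \textbf{20} (1988), 302--304.

\end{thebibliography}

\end{document}
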